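\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\F{{\mathbb F}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}} \def\cF{{\mathcal F}} \def\cP{{\mathcal P}}
\def\cM{{\mathcal M}} \def\cH{{\mathcal H}} \def\cA{{\mathcal A}}
\def\fm{{\mathfrak m}} \def\fp{{\mathfrak p}} \def\fa{{\mathfrak a}}
\def\bk{{\mathbf k}}
\DeclareMathOperator{\rk}{rk} \DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal} \DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL} \DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr} \DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\fin}{fin} \DeclareMathOperator{\sing}{sing}
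\def\step#1{\medskip\noindent{\bf #1}}

\begin{document}
\title[Rank growth in pure cubic fields]{Rank growth of elliptic curves in a positive proportion of pure cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $E/\Q$ be an elliptic curve of conductor $N$. According to Goldfeld \cite{Gol}, in almost all quadratic fields the rank of $E$ should grow by the least amount that the root number allows. For the fields $\Q(\sqrt[3]m)$, where the root numbers are computed in \cite{VD}, the corresponding prediction is that for $m$ outside a set of density zero
\begin{itemize}
\item[(a)] the rank goes up by at most one, and
\item[(b)] it does go up if the twisted root number is $-1$.
\end{itemize}
T.~Dokchitser \cite{Dok} proved that the rank goes up for infinitely many $m$, for every elliptic curve over a number field. His fields come from the values of one polynomial. We know of no curve without complex multiplication for which growth was known for a positive proportion of $m$.

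We prove (a) for all $E$ with surjective mod $3$ representation, and (b) in a family of positive density under an explicit condition on one Heegner point. Put $K=\Q(\mu_3)$. Our hypotheses are as follows.
\begin{itemize}
\item[(H1)] $\Gal(\Q(E[3])/\Q)=\GL_2(\F_3)$.
\item[(H2)] $N=N^+N^-$, where $N^-$ is a product of an even number of distinct primes $\equiv2\bmod 3$, and the primes dividing $N^+$ are $\equiv1\bmod 3$ and have Tamagawa number prime to $3$.
\item[(H3)] The Heegner point $y_K$ is not divisible by $3$ in $E(K)\otimes\Z_3$.
\end{itemize}
To define $y_K$, let $\phi$ be a parametrisation of $E$ by the Jacobian of the Shimura curve of discriminant $N^-$ and level $N^+$. For squarefree $c$ prime to $3N$, let $x_c$ be the usual CM point over the ring class field $K[c]$. Fix a prime $p\nmid3N$ with $a_p\not\equiv p+1\bmod3$ and set
$$
 P_c=(a_p-p-1)^{-1}\phi\bigl((T_p-p-1)x_c\bigr)\in E(K[c])\otimes\Z_3 .
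$$
On $X_0(N)$ this is $\phi(x_c-\infty)$. As $K$ has six units, the norm relations make $P_1$ divisible by $3$, and $y_K=P_1/3$.

Let $\cM$ be the set of squarefree $m>1$ that are cubes in $\Q_p$ for all $p\mid3N$. It has positive density, since it contains all squarefree $m>1$ with $m\equiv1\bmod 9N$.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)}. For all $m\in\cM$ outside a set of density zero,
$$
 \rk(E/\Q(\sqrt[3]m))=\rk(E/\Q)+1,\qquad
 \ord_{s=1}L(E/\Q(\sqrt[3]m),s)=\ord_{s=1}L(E/\Q,s)+1 .
$$
\end{theorem}

This has two halves. Let $r(m)$ be the corank of the $3^\infty$-Selmer group of $E/\Q(\sqrt[3]m)$ minus that of $E/\Q$; it is an upper bound for the growth of the rank. Let $\chi_m:G_K\to\Z/3$ be the Kummer character of $m$, and $\cO=\Z_3[\zeta]$ with $\zeta$ of order $3$. For $m\in\cM$ the character $\chi_m$ factors through $K[m]$, and we put
$$
 y_m=\sum_{g\in\Gal(K[m]/K)}gP_m\otimes\zeta^{\chi_m(g)}\in E(K[m])\otimes\cO .
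$$

\begin{theorem}\label{converse}
Assume {\rm(H1)--(H3)}. If $m\in\cM$ and $r(m)\le1$, then $y_m\neq0$.
\end{theorem}

\begin{theorem}\label{selmer}
Assume only {\rm(H1)}. Then $r(m)\le1$ for all squarefree $m>1$ outside a set of density zero.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
For almost all $m\in\cM$ we have $r(m)\le1$ and $y_m\ne0$. By (H1) the group $E(K[m])$ has no $3$-torsion, so $y_m$ has infinite order and the rank goes up by exactly one. Next, $L(E/\Q(\sqrt[3]m),s)=L(E/\Q,s)L(E/K,\chi_m,s)$, and the last factor has sign $-1$ by (H2). The height of $y_m$ is a multiple of $L'(E/K,\chi_m,1)$ by the Gross--Zagier formula \cite[Thm.~1.2]{YZZ}, so this factor has a simple zero.
\end{proof}

\step{Notation.} We assume (H1) throughout. Write $T=T_3E$, $V=E[3]$, $F=\Q(E[3])$ and $\lambda=\zeta-1$, so that $3\in\lambda^2\cO$. Let $\tau$ be complex conjugation, and let superscripts $\pm$ denote its eigenspaces. We identify $\mu_3$ with $\Z/3$ over $K$, and fix a non-trivial additive character $\psi$ of $\F_3$.

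If $L/K$ is abelian, the image of $G_L$ on $V$ contains the quaternion subgroup of $\SL_2(\F_3)$. So $V$ is absolutely irreducible over $L$, and $\Gal(L(E[3^M])/L)$ contains $-1$. Hence, for any finite-dimensional $U\subset H^1(L,V)$,
\begin{equation}\label{onto}
 \text{the evaluation map}\quad G_{L(E[3^M])}\longrightarrow\Hom(U,V)\quad\text{is onto.}
\end{equation}

A prime $\ell\nmid3N$ is {\em anomalous} if $H^0(K_v,V)\ne0$ for $v\mid\ell$. Then either $\ell$ is {\em inert} and $3\mid a_\ell$, or $\ell$ splits in $K$ and $a_\ell\equiv2\bmod3$. In the second case we call $\ell$ {\em unipotent} or {\em trivial} according as Frobenius has order $3$ or $1$ on $V$. At a non-anomalous prime, modules with composition factors $V$ have no local cohomology. A prime $q\nmid 3N$ is {\em $M$-deep} if its Frobenius is conjugate to $\tau$ on $E[3^M]$. The $1$-deep primes are the inert anomalous ones.

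Let $T_m$ be $T\otimes\cO$ twisted by $\zeta^{\chi_m}$. Its Tate dual is $T_{1/m}$, which is also its conjugate by $\tau$. Let $H^1_f(K_v,T_m)$ be the Bloch--Kato subgroup: it is the whole (finite) group $H^1(K_v,T_m)$ for $v\nmid3$, and the Kummer image for $v\mid3$. For a finite $\cO$-module $\Lambda$ we use the local condition $H^1_f(K_v,T_m)\otimes\Lambda\subset H^1(K_v,T_m\otimes\Lambda)$. The quotient is an extension of $\mathrm{Tor}_1(H^2,\Lambda)$ by $(H^1/H^1_f)\otimes\Lambda$, and $H^1/H^1_f$ is torsion-free. So the quotient preserves injections in $\Lambda$. As $H^0(K,V)=0$, it follows that {\em Selmer groups are left exact in the coefficients}.

Let $\Sel_k(m)\subset H^1(K,T_m/\lambda^k)$ be the Selmer group for these conditions. It is the $\lambda^k$-torsion of a group of $\cO$-corank $r(m)$. Write $\Sel(m)=\Sel_1(m)\subset H^1(K,V)$, and let $S_k(m)$ be the image of $\Sel_k(m)$ in it. The spaces $S_k(m)$ decrease, and have dimension $r(m)$ for large $k$.

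The local conditions defining $\Sel(m)$ are $\tau$-stable and Lagrangian for the local Tate pairings, which are symmetric (cf.~\cite{MR2}). They depend only on $m$ modulo local cubes. At $v\mid m$, $v\nmid 3N$, the condition is
\begin{equation}\label{cond}
 \chi_m\cup H^0(K_v,V)=\{z\in H^1(K_v,V):\chi_m\cup z=0\}.
\end{equation}
It meets the unramified classes trivially.

\step{Kolyvagin systems.} Until the end of the proof of Theorem \ref{converse} we also assume (H2) and (H3). For a prime $\ell\nmid3Nc$ we have
$$
 \Tr_{K[c\ell]/K[c]}P_{c\ell}=e_\ell P_c,\qquad
 e_\ell=a_\ell\ \ (\ell\text{ inert}),\qquad e_\ell=a_\ell-\Fr_v-\Fr_v^{-1}\ \ (\ell=v\bar v),
$$
with $y_K$ in place of $P_1$ when $c=1$. For inert $\ell$, we also have $P_{c\ell}\equiv\Fr_\ell P_c$ modulo the primes above $\ell$. See \cite[Prop.~3.7]{Gro}, \cite[Ch.~3--4]{Dar} and \cite[\S4]{Nek}.

Let $c>1$ and let $R$ be a finite $\cO$-algebra killed by $3^M$. Let $\Psi:\Gal(K[c]/K)\to R^*$ be a character of $3$-power order, trivial on the decomposition groups above $3N$, and let Galois act on $R$ through $\Psi$. For an $M$-deep $q\nmid c$, choose a generator $\sigma_q$ of $\Gal(K[cq]/K[c])$ and put $D_q=\sum_{i=0}^q i\sigma_q^i$. For a squarefree product $n$ of such primes, put $D_n=\prod D_q$. Then
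$$
 \sum_{g\in\Gal(K[c]/K)}gD_nP_{cn}\otimes\Psi(g)
$$
is invariant modulo $3^M$, and descends to a class $\kappa_n(c,\Psi)\in H^1(K,T\otimes R)$. The local cohomology at $q$ is the sum of its unramified part and its {\em transverse} part, which consists of the classes that split over $K[cq]$. The classes $\kappa_n$ have the following properties.
\begin{itemize}
\item[(K1)] $\kappa_n$ is a Kummer class above $3N$, and is unramified outside $3Ncn$.
\item[(K2)] $\kappa_n$ is transverse at every $q\mid n$.
\item[(K3)] $\loc_q\kappa_{nq}=\varphi_q(\loc_q\kappa_n)$. Here $\varphi_q$ is a fixed isomorphism from the unramified to the transverse part of $H^1(K_q,E[3^M])$, and it anticommutes with $\tau$.
\item[(K4)] $\kappa_n(c\ell,\Psi)=\Psi(e_\ell)\kappa_n(c,\Psi)$ if $\Psi$ factors through $K[c]$.
\end{itemize}
These are Kolyvagin's standard computations (\cite[\S\S4--6]{Gro}, \cite[\S1.7]{How}), and we recall the reasons. Above $3N$ the class is Kummer over an unramified extension. This descends because $3$ is a good prime, the Tamagawa numbers at $N^+$ are prime to $3$, and the primes of $N^-$ split completely in $K[cn]/K$. For (K2), the point $D_nP_{cn}$ reduces modulo $q$ to a multiple of $q(q+1)/2$. The map $\varphi_q$ is $(a_q-(q+1)\Fr_q)/3^M:E(\F_{q^2})/3^M\to E[3^M]$, read as the value of a homomorphism on $\sigma_q$. Finally, (K4) is the norm relation.

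A family $(\kappa_n)$ satisfying (K1)--(K3) is a {\em Kolyvagin system}. Such systems are again left exact in the coefficients. In particular, a system that vanishes modulo an ideal has coefficients in that ideal.

In the next two lemmas $\bk$ is a field of characteristic $3$, and $\cF$ is a $\tau$-stable Lagrangian Selmer structure on $V\otimes\bk$. Also, $\cP$ is a set of inert anomalous primes at which $\cF$ is unramified, containing almost all $M$-deep primes. For a squarefree product $n$ of primes in $\cP$, let $\Sel_\cF(n)$ be the Selmer group of $\cF$ made transverse at $n$. A {\em system for $\cF$} is a family $\kappa_n\in\Sel_\cF(n)$ satisfying (K3).

\begin{lemma}\label{rigid}
Let $\kappa$ be a non-zero system for $\cF$.
\begin{itemize}
\item[(i)] $\kappa_n\ne0$ if and only if $\dim\Sel_\cF(n)=1$.
\item[(ii)] For every $n$ we have $\kappa_{nn'}\ne0$ for some product $n'$ of at most $\dim\Sel_\cF(n)$ further $M$-deep primes.
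\item[(iii)] For every anomalous $\ell\notin\cP$ there is an $n$ with $\loc_\ell\kappa_n\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
We use two facts. First, given non-zero eigenclasses, at most two of each sign, there are infinitely many $M$-deep primes at which all of them are locally non-zero. Indeed, taking coordinates we may assume $\bk=\F_3$. At a prime with Frobenius $\tau g$, where $g\in G_{K(E[3^M])}$, a class $s$ of sign $\pm$ localises to $(1\pm\tau)s(g)$. Now use \eqref{onto} and Chebotarev's theorem, noting that some linear form is non-zero on any two non-zero vectors.

Second, for $q\in\cP$ each $H^1(K_q,V)^\pm$ is a hyperbolic plane, whose isotropic lines are the unramified and the transverse one. By global duality, the Selmer group relaxed at $q$ maps onto one of them. Write $n*q$ for $n/q$ if $q\mid n$, and for $nq$ otherwise. Then passing from $n$ to $n*q$ lowers $\dim\Sel_\cF(n)^\pm$ by one if this space is locally non-zero at $q$. Otherwise it raises the dimension by one, and the new space is locally non-zero at $q$.

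Suppose $\kappa_n^\epsilon\ne0$, and choose $q$ with $\loc_q\kappa_n^\epsilon\ne0$. Then $\loc_q\kappa_{nq}^{-\epsilon}\ne0$ by (K3). If there were a non-zero $t\in\Sel_\cF(n)^{-\epsilon}$, we could also arrange that $\loc_qt\ne0$. Then $\kappa_{nq}^{-\epsilon}$ and $t$ would pair non-trivially at $q$ only, against reciprocity. So $\Sel_\cF(n)^{-\epsilon}=0$. For the same reason $\Sel_\cF(nq)^\epsilon=0$, and therefore $\dim\Sel_\cF(n)=1$.

Call $n$ {\em minimal} if $\Sel_\cF(n)$ is a line, and let $s_n$ be a generator. If $\loc_qs_n\ne0$, then $n*q$ is minimal and $\loc_qs_{n*q}\ne0$. By (K3), $\kappa$ then vanishes at both of $n$ and $n*q$ or at neither.

Let $n,n'$ be minimal and let $\ell$ be anomalous. Relaxing $\Sel_\cF(n)$ at $\ell$ produces a non-zero class $t$ of sign opposite to $s_n$. Choose $q\nmid nn'\ell$ at which $s_n$, $s_{n'}$ and $t$ are locally non-zero. Then $nq$ and $n'q$ are minimal, and reciprocity for $s_{nq}$ and $t$ gives $\loc_\ell s_{nq}\ne0$. Taking $n'=n$ with $\kappa_n\neq0$ proves (iii). If instead $\ell$ divides exactly one of $n$ and $n'$, we may replace them by $(nq)*\ell$ and $n'q$, which differ in fewer primes. By induction $\kappa_n=0$ if and only if $\kappa_{n'}=0$, which proves (i).

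All the $\Sel_\cF(n)$ have odd dimension, by the second fact and (i). For (ii), keep adding a prime at which each non-zero eigenspace is locally non-zero. This lowers the larger of the two dimensions until a minimal index is reached.
\end{proof}

Let $\ell$ be a trivial prime. Let $\chi$ and $\eta$ be characters $G_K\to\Z/3$ inverted by $\tau$, with $\chi$ ramified at $\ell$, and $\eta$ unramified and non-zero there. For $v\mid\ell$, every $z\in H^1(K_v,V)$ is uniquely $\chi\otimes\sing z+\eta\otimes\fin z$ with $\sing z,\fin z\in V$. The condition $\fin=t\cdot\sing$ is Lagrangian and $\tau$-stable, and $t=\infty$ gives the unramified condition. Given such primes $\ell_1,\dots,\ell_s\notin\cP$, let $\cF_t$ be $\cF$ with the condition at each $\ell_i$ replaced by $\fin=t_i\cdot\sing$.

\begin{lemma}\label{degree}
Let $\kappa(t)$ be a non-zero polynomial in $t_1,\dots,t_s$ that is identically a system for $\cF_t$. Then its total degree is at least $2s$. If it is $2s$, then $\kappa(0)\ne0$.
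\end{lemma}

\begin{proof}
Let $s=1$ and suppose that $\kappa(t)=\alpha+t\beta$. At $\ell=\ell_1$ we get $\fin\alpha=0$, $\fin\beta=\sing\alpha$ and $\sing\beta=0$. If $\beta=0$, then $\loc_\ell\alpha=0$, contradicting Lemma \ref{rigid}(iii). So $\beta$ is a non-zero system for $\cF_\infty$, and we may choose $n$ with $\loc_\ell\beta_n\ne0$. For every $t\in\bk$ the class $\alpha_n+t\beta_n$ is ramified at $\ell$, so every $\Sel_{\cF_t}(n)$ is a line.

On the other hand, one eigenspace of $\Sel_{\cF_\infty}(n)$ is zero. Relaxing it at $\ell$ gives a plane whose localisation is Lagrangian and contains no non-zero unramified class. So it is a graph $\fin=\Theta\cdot\sing$. Isotropy says that $u$ and $\Theta u$ have trivial Weil pairing for all $u$, so $\Theta$ is a scalar $t_0$. Then $\dim\Sel_{\cF_{t_0}}(n)\ge2$, a contradiction. Thus the degree is at least $2$. If it is $2$ and $\kappa(0)=0$, dividing by $t$ contradicts what we have just proved.

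In general, the case $s=1$ over $\bk(t_1,\dots,t_{s-1})$ shows that $\kappa$ has degree at least $2$ in $t_s$. Its leading coefficient $\kappa'$ is unramified at $\ell_s$, so by induction it has degree at least $2s-2$. If $\deg\kappa=2s$, both bounds are equalities, and $\kappa'(0)\ne0$ by induction. Now apply the case $s=1$ to $\kappa(0,\dots,0,t_s)$.
\end{proof}

The next lemma carries (H3) from the trivial character to every $\chi_m$. The difficulty is that each anomalous prime of $m$ makes $y_m$ more divisible by $\lambda$.

\begin{lemma}\label{primitive}
Let $m\in\cM$ and $k\ge1$. For large $M$ there is a Kolyvagin system for $T_m/\lambda^k$, indexed by the products of $M$-deep primes not dividing $m$, with the following properties. It is non-zero modulo $\lambda$, each $\kappa_n$ satisfies the conditions of $\Sel_k(m)$ away from $n$, and $\kappa_1=0$ if $y_m=0$.
\end{lemma}

\begin{proof}
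Let $\cA$ be the set of anomalous primes dividing $m$. We first separate them by auxiliary characters. As $F\cap\Q^{\rm ab}=K$, every reduced residue class contains non-anomalous primes. For $\ell\in\cA$, choose such a prime $p$ with $p\ell\equiv1\bmod 9Nm/\ell$ and $p\equiv m/\ell\bmod\ell$, and put $\chi^{(\ell)}=\chi_{p\ell}$. This character agrees with $\chi_m$ locally at $\ell$, and is locally trivial at $3N$ and at the rest of $\cA$. The difference $\chi^{(0)}=\chi_m-\sum\chi^{(\ell)}$ is locally trivial at $3N$ and at $\cA$.

For split $\ell=v\bar v\in\cA$ we also need a ring class character $\eta_\ell:G_K\to\Z/3^M$ of non-anomalous prime conductor $p$, with $\eta_\ell(\Fr_v)=1$, that is locally trivial at $3N$ and at the rest of $\cA$. For $p\equiv1\bmod3^{M+1}$, the $3^M$-th power residue symbol of $\pi/\bar\pi$ modulo a prime above $p$ is a ring class character of $(\pi)$. It is trivial on inert and ramified primes. The elements $\pi/\bar\pi$, for the split primes of $Nm$, are independent in Kummer theory, so we can prescribe their symbols by a Frobenius condition in a $3$-extension of $K$. Multiplying this Frobenius by $-1\in\SL_2(\F_3)$ if necessary makes $p$ non-anomalous.

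Let $c_0>1$ be a product of non-anomalous primes that includes all those ramified in the characters above. Let $G$ be the product of cyclic groups $\langle\sigma_\ell\rangle$ of order $3$, for $\ell\in\cA$, and $\langle\gamma_\ell\rangle$ of order $3^M$, for split $\ell\in\cA$. Put $\gamma_\ell=1$ for inert $\ell$, and
$$
 \Psi=\zeta^{\chi^{(0)}}\prod\sigma_\ell^{\chi^{(\ell)}}\prod\gamma_\ell^{\eta_\ell}:G_K\longrightarrow\cO[G]^* .
$$
For disjoint $J,D\subset\cA$, let $R_{J,D}$ be the quotient of $\cO[G]/\lambda^{2M-|J|}$ in which $\sigma_\ell=\zeta$ and $\gamma_\ell=1$ for $\ell\in J$, and $\sigma_\ell=1$ for $\ell\notin J\cup D$. We define systems $\kappa^{J,D}$ over $R_{J,D}$, unramified at $\cA\setminus(J\cup D)$, such that
\begin{equation}\label{norm}
 \kappa^{J,D\cup\{\ell\}}\bmod(\sigma_\ell-1)=e_\ell\,\kappa^{J,D},\qquad
 e_\ell=a_\ell\quad\text{or}\quad a_\ell-\gamma_\ell-\gamma_\ell^{-1}.
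\end{equation}
Start with $\kappa^{\emptyset,D}=\kappa(c_0\prod_{\ell\in D}\ell,\Psi)$, for which \eqref{norm} is (K4). By \eqref{norm}, the specialisation of $\kappa^{J,D\cup\{\ell\}}$ at $\sigma_\ell=\zeta$, $\gamma_\ell=1$ vanishes modulo $\lambda$. Its quotient by $\lambda$ is $\kappa^{J\cup\{\ell\},D}$, and \eqref{norm} persists because the quotient is unique. Let $\bar\kappa^J$ be the reduction of $\kappa^{J,\emptyset}$ modulo the maximal ideal.

We will use leading terms. Map $R_{J,D}$ to $\cO[t_\ell:\ell\in D]/\fm^{2M-|J|}$, where $\fm=(\lambda,t_\ell)$ and $D$ consists of split primes. Do this by $\sigma_\ell\mapsto\zeta$ and $\gamma_\ell\mapsto1+t_\ell$ for $\ell\in D$, and $\gamma_\ell\mapsto1$ otherwise. Let $h$ be the largest integer such that the image of $\kappa^{J,D}$ has coefficients in $\fm^h$. Its {\em leading term} $z$ is a form of degree $h$ in $\lambda$ and the $t_\ell$, whose coefficients are Kolyvagin systems for $V$. Since $e_\ell\equiv-t_\ell^2/(1+t_\ell)\bmod\lambda$, we see from \eqref{norm} that
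\begin{equation}\label{modlambda}
 \kappa^{J,D}\equiv\pm\prod_{\ell\in D}t_\ell^2\cdot\bar\kappa^J+(\text{higher order})\pmod\lambda .
\end{equation}
So $h\le2|D|$ if $\bar\kappa^J\neq0$. Write $\Psi\equiv1+\xi\bmod\fm^2$. As $3\in\fm^2$ and $z$ lifts to $\fm^h/\fm^{h+2}$, we have
\begin{equation}\label{obstruction}
 \xi\cup z=0 .
\end{equation}
Locally, $\xi=\lambda\chi_m$ at $\ell\in J$ and $\xi=\lambda\chi_m+t_\ell\eta_\ell$ at $\ell\in D$. Hence the coefficients of $z$ satisfy \eqref{cond} at $J$. In particular $\bar\kappa^J$ is a system for a Lagrangian structure, namely \eqref{cond} at $J$ and the unramified condition at $\cA\setminus J$. We now treat the three kinds of primes in turn.

{\em Inert primes.} Let $J$ be the set of inert primes in $\cA$, and $n_0$ their product. For $q\in J$ and a suitable generator $\sigma$ of $\Gal(K[c_0q]/K[c_0])$, we have $\sum_i\sigma^i\otimes\zeta^i\equiv\Tr+\lambda D_q\bmod\lambda^2$. The trace contributes a factor $a_q\in\lambda^2\cO$. Expanding the product over $q\in J$ gives $\bar\kappa^J_n=\pm\kappa_{nn_0}(c_0,1)$, where the class on the right is formed with $M=1$. Now $\kappa_1(c_0,1)$ is a unit times $y_K$, because the $e_p$ are units for non-anomalous $p$. So it is non-zero by (H3), and Lemma \ref{rigid}(ii) gives $\bar\kappa^J\ne0$.

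{\em Unipotent primes.} Suppose $\bar\kappa^J\ne0$, and take $D=\{\ell\}$ with $\ell$ unipotent. Here $H^0(K_v,V)=(\Fr_v-1)V$, so $\eta_\ell\cup H^0(K_v,V)=0$, and by duality $\eta_\ell\cup H^1(K_v,V)=0$. By \eqref{obstruction}, the coefficients of $z$ satisfy \eqref{cond} at $\ell$. If $h=2$, then one of them is $\pm\bar\kappa^J$ by \eqref{modlambda}. This system is also unramified at $\ell$, hence locally trivial there, which contradicts Lemma \ref{rigid}(iii). So $h\le1$, and \eqref{modlambda} forces $z=\lambda\kappa'$ with $\kappa'\ne0$. Setting $t_\ell=0$ gives $\bar\kappa^{J\cup\{\ell\}}=\kappa'\ne0$.

{\em Trivial primes.} Now let $J$ consist of all inert and unipotent primes in $\cA$, and $D$ of all trivial ones. We know that $\bar\kappa^J\ne0$, so $h\le2|D|$. At $\ell\in D$, equation \eqref{obstruction} reads $\lambda\fin z=t_\ell\sing z$. So Lemma \ref{degree} applies to $z$ with $\lambda$ set equal to $1$. It shows that $h=2|D|$ and that the coefficient of $\lambda^h$ is non-zero. Set all $t_\ell=0$ and divide by $\lambda^h$. The result is a system for $T_m/\lambda^{2M-|J|-h}$ that is non-zero modulo $\lambda$.

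Take $M$ with $2M-|J|-h>k$ and reduce this system modulo $\lambda^k$. At $v\mid m$ the group $H^2(K_v,T_m)$ is killed by $\lambda$, so a class that lifts modulo $\lambda^{k+1}$ comes from $H^1(K_v,T_m)$. This gives the local conditions. Finally, $\kappa_1$ was obtained by division from the Kummer class of a multiple of $y_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Suppose that $y_m=0$. The {\em valuation} of a class is the largest $v$ such that it vanishes modulo $\lambda^v$. For the system of Lemma \ref{primitive} modulo $\lambda^k$, let $v_r(k)\le k$ be the least valuation of a $\kappa_n$ with $r$ primes in $n$. Then $v_0(k)=k$, while $v_r(k)=0$ for some $r\le\dim\Sel(m)$ by Lemma \ref{rigid}(ii). Let $r\ge1$ be least such that $v_r(k)$ does not tend to infinity.

Then there is a fixed $v$ with the following property. For arbitrarily large $j$, there is a system modulo $\lambda^{3j}$ that vanishes at all indices with $r-1$ primes, and has a class $\kappa_n$ of valuation $v$ with $r$ primes in $n$. By (K3), every $\kappa_{n'}$ with $r$ primes in $n'$ is locally trivial at $n'$, and so lies in $\Sel_{3j}(m)$.

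Fix $q\mid n$, and consider the Selmer group of $T_{1/m}/\lambda^{3j}$ that is transverse at $n/q$ and relaxed at $q$. Its image in the local cohomology $(\cO/\lambda^{3j})^4$ at $q$ is the annihilator of its own $\tau$-conjugate. So the image has length $6j$ and contains $(\cO/\lambda^j)^2$. Hence the corresponding group modulo $\lambda^j$ contains classes $t_1,t_2$ that are independent modulo $\lambda$. From now on we work modulo $\lambda^j$, and write $\kappa_n=\lambda^vs$.

We claim that there is a new $M$-deep prime $q'$ such that $\loc_{q'}s\not\equiv0\bmod\lambda^6$ and $\det(\loc_{q'}t_1,\loc_{q'}t_2)\not\equiv0\bmod\lambda^3$. Let $L=K(E[3^M],\sqrt[3]m)$. At a prime with Frobenius $\tau g$, where $g\in G_L$, a class $u$ localises to $u[g]=u(g)+u(\tau g\tau)$. Choose $\delta\in G_K$ that is trivial on $E[3^M]$ and has $\chi_m(\delta)=1$. Then
$$
 u[\delta g\delta^{-1}]=\zeta^{\pm1}u(g)+\zeta^{\mp1}u(\tau g\tau).
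$$
So the $\cO$-span of the pairs $(t_1[g],t_2[g])$ contains every $\lambda(t_1(g),t_2(g))$. By \eqref{onto}, the quadratic form $\det$ is non-zero modulo $\lambda^3$ on this span. Since $g\mapsto u[g]$ is additive, $\det(t_1[g_1],t_2[g_1])\not\equiv0\bmod\lambda^3$ for some $g_1$. Similarly $s[g_2]\not\equiv0\bmod\lambda^2$ for some $g_2$. One of $g_1$ and $g_1g_2^9$ now proves the claim.

By (K3), some $\langle\kappa_{nq'},t_i\rangle_{q'}$ has valuation at most $v+7$. By reciprocity the same bound holds for $\loc_q\kappa_{nq'}$, and hence for $\loc_q\kappa_{nq'/q}$. Thus $\kappa_n$ and $\kappa_{nq'/q}$ lie in $\Sel_j(m)$, and their localisations at $(q,q')$ are $(0,*)$ and $(*,0)$, with both entries $*$ of valuation at most $v+7$. Therefore $\dim S_{j-v-7}(m)\ge2$. Letting $j\to\infty$ gives $r(m)\ge2$.
\end{proof}

\step{The size of $\Sel(m)$.} We turn to Theorem \ref{selmer}, and assume only (H1). The letter $C$ denotes constants that may change from line to line, and $y=\exp((\log\log X)^2)$. The main analytic input is the following estimate.

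\begin{lemma}\label{sieve}
Fix a number field $F'$ and $C\geq1$. Let $(\theta_i)$ be a list of at most $Y\le U^C$ irreducible characters of $G_{F'}$, none occurring more than $D$ times. Suppose that any two factor through a supersolvable group of order at most $C$, unramified outside a set of primes with product at most $U^C$. Then there are $\beta>0$ and $C'$, depending only on $F'$ and $C$, such that for all $|g(\fp)|\le1$,
$$
 \sum_i\Bigl|\sum_{N\fp\le U}g(\fp)\theta_i(\fp)\Bigr|\ll YU(\log U)^{C'}(D/Y)^\beta .
$$
Here $\theta_i(\fp)$ is the value at Frobenius, or $0$ if $\theta_i$ is ramified at $\fp$.
\end{lemma}

\begin{proof}
Extend $\theta_i$ multiplicatively to squarefree ideals, and let $j$ be a large constant. Up to $O(U^{j-1})$, the $j$-th power of the inner sum is $\sum g'(\fa)\theta_i(\fa)$. This sum runs over squarefree $\fa$ of norm at most $U^j$, and $|g'|\le j!$. By the inequalities of H\"older and Cauchy, it is enough to show that
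$$
 \sum_{i,i'}\Bigl|\sum_{N\fa\le U^j}\theta_i(\fa)\overline{\theta_{i'}(\fa)}\Bigr|\ll YDU^j(\log U)^{C'} .
$$
The pairs with $\theta_i=\theta_{i'}$ are within this bound. For the others, the Dirichlet series of the inner sum is $L(s,\theta_i\bar\theta_{i'})$ times an Euler product that is $U^{O(1)}$ for $\Re s\ge3/4$. Supersolvable groups are monomial. So this $L$-function is a product of non-trivial Hecke $L$-functions, of bounded degree and of conductor $U^{O(1)}$. By convexity the inner sum is $\ll U^{O(1)+j(1-\beta_0)}$, with $\beta_0>0$ and $O(1)$ independent of $j$. This is $\ll U^j/Y$ for large $j$.
\end{proof}

Let $\Sel^0(m)$ consist of the classes in $\Sel(m)$ that are locally trivial at all primes $\ell>y$ dividing $m$.

\begin{lemma}\label{moment}
We have $\Sel^0(m)=0$ for all but $o(X)$ squarefree $m\le X$. For every $\varepsilon>0$ there is a $d$ such that $\dim\Sel(m)\le d$ for all but $(\varepsilon+o(1))X$ of them.
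\end{lemma}

\begin{proof}
The two eigenspaces of $\Sel(m)$ are Selmer groups over $\Q$, for $E[3]$ and for its twist by $K$. Both modules have image $\GL_2(\F_3)$. In this proof $V$ denotes either one, and $\Sel$ and $\Sel^0$ the corresponding eigenspaces.

Put $W_\ell=H^0(\Q_\ell,V(-1))$, and write $(a)\in H^1(\Q,\mu_3)$ for the class of $a$. For $\ell\nmid3N$, the space $W_\ell$ is the quotient of $H^1(\Q_\ell,V)$ by the unramified classes. The condition \eqref{cond} becomes $(m)\cup W_\ell$.

Fix a finite set $\Sigma_0$ containing $\infty$ and the primes of $3N$, so large that a class unramified outside $\Sigma_0$ and trivial on $\Sigma_0$ is zero. By global duality, for $\ell\notin\Sigma_0$ there is a linear map $c_\ell:W_\ell\to H^1(\Q,V)$ such that $c_\ell(w)$ has residue $w$ at $\ell$ and is unramified outside $\Sigma_0\cup\{\ell\}$.

Write $m=m_1m_2$, where $m_1$ is the product of the primes $\le y$. Discarding $o(X)$ values of $m$, we may assume that $\omega(m_1)\le(\log\log X)^{1/2}$ and $\omega(m_2)\ge2$. Let $\Sigma$ consist of $\Sigma_0$ and the primes of $m_1$, and let $H$ be the group of classes unramified outside $\Sigma$. Then $|H|\le C^{|\Sigma|}=(\log X)^{o(1)}$ and $\log\log 3m_1=o(\log\log X)$.

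{\em The group $\Sel^0$.} A coordinate of a non-zero $h\in H$ is a cubic Hecke character $\theta$ of $F$, of conductor $\ll m_1^{48}$. From $|L(1+1/\log X,\theta)|\ll\log2m_1$ we get
$$
 \sum_{N\fp\le X}\frac{\Re\,\theta(\fp)}{N\fp}\le o(\log\log X).
$$
So the primes $\ell\le X$ with $\loc_\ell h\ne0$ satisfy $\sum1/\ell\ge(\frac1{72}-o(1))\log\log X$. By Brun's sieve, the number of $m_2\le X/m_1$ divisible by none of them is $\ll Xm_1^{-1}(\log X)^{-1/73}$. Summing over $h$ and $m_1$, and using $\sum1/m_1\ll\log y$, we obtain $\sum_m(|\Sel^0|-1)=o(X)$.

{\em The group $\Sel$.} Put $W=\bigoplus_{\ell\mid m_2}W_\ell$ and $c(w)=\sum c_\ell(w_\ell)$. The local conditions are their own annihilators, so
$$
 |\Sel|=\frac1{|W|}\sum_{w,w'\in W}\ \sum_h\
 \psi\Bigl(\sum_{\ell\mid m_2}\langle h+c(w),(m)\cup w'_\ell\rangle_\ell\Bigr).
$$
Here $h$ runs over the elements of $H$ for which $h+c(w)$ satisfies the conditions at $\Sigma$. The terms with $w=0$ add up to $|\Sel^0|$. The Selmer group relaxed at $m_2$ has order $|W||\Sel^0|$ by global duality, so the terms with $w\neq0$ and $w'\in\F_3w$ contribute at most $3|\Sel^0|$. We show that the terms with $w,w'$ independent contribute $o(X)$ to the sum over $m$. Then $\sum_m(|\Sel|-4)\le o(X)$, and the lemma follows.

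Fix a place above each prime, so that $\Fr_\ell\in\GL_2(\F_3)$ and $W_\ell\subset V(-1)$. Write $m_2=\ell_1\cdots\ell_r$ in all $r!$ orders. Fix $m_1$, $h$, $r$ and the triples $(\Fr_{\ell_i},w_i,w_i')$, of which there are $C^r$ choices. Let $e$ be the Weil pairing. By independence, there are indices $i\ne j$ for which one of the following holds:
\begin{itemize}
\item[(1)] $e(w_i,w_i')\ne0$ or $e(w_j,w_j')\neq0$;
\item[(2)] $(w_i,w_i')=(a_iu_i,b_iu_i)$ and $(w_j,w_j')=(a_ju_j,b_ju_j)$, with $u_i,u_j\ne0$ and $a_ib_j\ne a_jb_i$.
\end{itemize}
Fix all the primes except $\ell=\ell_i$ and $p=\ell_j$; by symmetry assume $\ell<p$. Fix also the localisations at $\Sigma$ of $(\ell)$, $(p)$, $c_\ell(w_i)$, $c_\ell(w_i')$ and $c_p(w_j)$, in $C^{|\Sigma|}$ ways.

Expand the argument of $\psi$, using that unramified classes pair trivially. Only four terms depend on both $\ell$ and $p$. One is $\langle c_p(w_j),(\ell)\cup w_i'\rangle_\ell$, to which we apply reciprocity for $c_p(w_j)$ and $c_\ell(w_i')$. Up to a constant, the four terms then add up to
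\begin{multline*}
 \langle c_\ell(w_i),(p)\cup w_j'\rangle_p-\langle c_\ell(w_i'),(p)\cup w_j\rangle_p\\
 +\langle(p)\cup w_j,(\ell)\cup w_j'\rangle_p+\langle(\ell)\cup w_i,(p)\cup w_i'\rangle_\ell .
\end{multline*}
Let $F'\subset F$ be the field fixed by $\Fr_p$, and $\fp$ its chosen prime of degree one above $p$. The expression above is the value at $\fp$ of a character $\theta_\ell=\pm\theta'\pm\theta''+\theta'''$ in $H^1(F',\Z/3)$, unramified outside $\Sigma_0\cup\{\ell\}$. Here
$$
 \theta'=c_\ell(w_i)\cup w_j'-c_\ell(w_i')\cup w_j,\qquad \theta''=(\ell)\cup e(w_j,w_j'),
$$
and $\theta'''$ comes from a Dirichlet character modulo $\ell$, which is non-trivial exactly when $e(w_i,w_i')\ne0$.

We claim that $\theta_\ell$ is ramified above $\ell$. Restrict to $F$. Then $-1\in\GL_2(\F_3)$ negates $\theta'$, while the group acts on $\theta''$ by the determinant and on $\theta'''$ trivially. So it suffices that one of the three is ramified above $\ell$. In case (1) this holds for $\theta''$ or $\theta'''$. In case (2), $\theta'$ is a non-zero multiple of $c_\ell(u_i)\cup u_j$. Its residues at the primes above $\ell$ are the $e(gu_i,u_j)$ for $g\in\GL_2(\F_3)$, and these are not all zero.

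It remains to bound $\sum f(\ell)g(p)\psi(\theta_\ell(\fp))$ over $y<\ell<p$ with $\ell p\le Z$. Here $|f|,|g|\le1$, and $Z$ is $X$ divided by $m_1$ and the fixed primes. Put $\Delta=y^{-\beta/2}$, with $\beta<1$ as in Lemma \ref{sieve}, and cut the range of $\ell$ into blocks $(Y/(1+\Delta),Y]$. In each block replace the range of $p$ by $Y<p\le Z/Y$, at a cost of $O(\Delta^2Z)$. Lemma \ref{sieve} with $D=1$ bounds each block by $O(Zy^{-\beta}(\log X)^C)$. So the sum is $\ll Zy^{-\beta/2}(\log X)^C$. Summing over everything that was fixed gives
$$
 \ll Xy^{-\beta/2}(\log X)^C\sum_r\frac{(C\log\log X)^r}{r!}=o(X).\qedhere
$$
\end{proof}

\step{Cells.} To control the spaces $S_k(m)$, we vary a few primes of $m$ without changing $\Sel(m)$. Fix integers $d,B,n\ge2$ and a small $\delta>0$. Constants may now depend on these.

The primes with Frobenius $-1$ on $V$ are split and non-anomalous, and have density $1/48$. For $0\le i\le B$, let $I_i$ be the set of such primes in $(X^{\delta^{i+2}},X^{\delta^{i+1}}]$. Cut each $I_i$ into intervals $(U,2^{1/(B+1)}U]$.

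A {\em cell} consists of a squarefree $m'$ and non-empty sets $P_0,\dots,P_B$. Each $P_i$ is the set of primes $p\nmid m'$ in one such interval of $I_i$, with lower end $U_i$, that have prescribed classes in $\Q_\ell^*/\Q_\ell^{*3}$ for all $\ell\mid3Nm'$. We require $m'\prod U_i\le X$. The {\em members} of the cell are the integers $m=m'p_0\cdots p_B\le2X$ with $p_i\in P_i$. They all have the same $S=\Sel(m)$ and the same $\Sel^0(m)$. The cell is {\em relevant} if $\dim S\le d$, $\Sel^0(m)=0$ and $\omega(m')\le2\log\log X$.

Fix a relevant cell with a member $m_0$, and let $\Sigma$ be the set of places above $3Nm'$. Let $L_0/K$ be generated by the cube roots of the ratios $p/p'$ with $p,p'$ in the same $P_i$. It splits completely at $\Sigma$. Put $R=\cO[\Gal(L_0/K)]/\lambda^{B+1}$, with the tautological Galois action. Each member $m$ gives a map $R\to\cO/\lambda^{B+1}$, which turns $T_{m_0}\otimes R$ into $T_m/\lambda^{B+1}$.

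As in Lemma \ref{rigid}, choose a set $Q$ of at most $d$ primes, $(B+1)$-deep and not dividing $m'$, such that $\loc_Q$ is injective on $S$. For $q\in Q$, fix a Frobenius element $f_q\in G_\Q$ that agrees with $\tau$ on $FL_0$, and use the corresponding decomposition group.

For a finite $R$-module $\Lambda$, let $\cH(\Lambda)\subset H^1(K,T_{m_0}\otimes\Lambda)$ be the Selmer group with the conditions $H^1_f\otimes\Lambda$ at $\Sigma$, relaxed at $Q$ and unramified elsewhere. The dual Selmer group is zero for $\Lambda=\F_3$, hence for all $\Lambda$ by left exactness. The Greenberg--Wiles formula then gives $|\cH(\Lambda)|=|\Lambda|^{2|Q|}$. So $\cH$ is exact, $\cH(R)$ is free of rank $2|Q|$, and $\cH(\Lambda)=\cH(R)\otimes\Lambda$.

Fix a basis of $\cH(R)$. Evaluating classes on the $f_q^2$ and on generators of tame inertia at $Q$ gives a pair $A=(A_f,A_s)$ of square matrices over $R$. For $k\le B+1$, the group $\Sel_k(m)$ is the kernel of $A_s(m)$ modulo $\lambda^k$. Thus $S_k(m)$ consists of the $a\in S$ with a lift $\hat a$ such that $A_s(m)\hat a\equiv0\bmod\lambda^k$.

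Regard $b\in S$ also as a row vector, through the local pairings at $Q$. This identifies $S$ with the left kernel of $A_s$ over $\F_3$. Let $S_k'(m)$ consist of the $b$ with a lift $\hat b$ such that $\hat bA_s(m)\equiv0\bmod\lambda^k$. It has the same dimension as $S_k(m)$. For $k\le B$, $a\in S_k(m)$ and $b\in S'_k(m)$, we have
\begin{equation}\label{drop}
 f(m):=\lambda^{-k}\,\hat bA_s(m)\hat a\not\equiv0\bmod\lambda\quad\Longrightarrow\quad a\notin S_{k+1}(m).
\end{equation}

A {\em $j$-cube} $\square$ is a choice of pairs $p_i,p_i'$ in $j$ of the sets $P_i$. It defines characters $\chi_i=\chi_{p_i/p_i'}$ and a mixed difference operator $\Delta_\square$ on functions on the cell. It also defines a ring $\Omega_\square=\F_3[x_i]/(x_i^2)$, to which $R$ maps by $\sigma\mapsto\prod(1+\chi_i(\sigma)x_i)$. Checking on group elements shows that, for $u\in R$ and $j\le B$,
\begin{equation}\label{diff}
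 \Delta_\square u\equiv\lambda^j\cdot\bigl(\text{coefficient of }\textstyle\prod x_i\text{ in the image of }u\bigr)\pmod{\lambda^{j+1}} .
\end{equation}
Call $\square$ {\em flat} if the image of $A$ over $\Omega_\square$ has entries in $\F_3$.

Fix $a,b\in S$ and $1\le k\le B$, and let $\square$ be a flat cube in the directions $1,\dots,k-1$. Write $\Omega=\Omega_\square$, and let $\vartheta\in\Omega^\vee$ be the coefficient of $\prod x_i$. By flatness, $\loc_Q\cH(\Omega)=\loc_Q\cH(\F_3)\otimes\Omega$. So there is an $\tilde a\in\cH(\Omega)$ with $\loc_Q\tilde a=\loc_Qa\otimes1$. By global duality there is also a $\tilde b\in\cH(\Omega^\vee)$ with $\loc_Q\tilde b=\loc_Qb\otimes\vartheta$. Both are unramified at $Q$.

Choose cocycles for these classes. Their cup product is locally trivial everywhere, so $\tilde a\cup\tilde b=d\epsilon$ for a cochain $\epsilon$ with values in $\mu_3$. At a place $v$ above a prime of some $P_i$, write $\tilde a=d\alpha_v$ locally. Then $\epsilon_v=\epsilon-\alpha_v\cup\tilde b$ is a local character. As $K$ has class number one, we can change $\epsilon$ by a Kummer cocycle so that these $\epsilon_v$ are unramified, and $\epsilon$ is unramified at all other places outside $\Sigma$. For $p\in P_0$ put
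$$
 \Phi_\square(p)=\sum_{v\mid p}\epsilon_v(\Fr_v)\in\F_3 .
$$

\begin{lemma}\label{symbol}
Suppose that $A$ is constant modulo $\lambda^k$ on the $2^k$ vertices of a cube $\square'=\square\times(p,p')$, where $p,p'\in P_0$ and the remaining primes are fixed. Suppose that $a\in S_k(m)$ and $b\in S'_k(m)$ at these vertices. Then $\square$ is flat, and with a universal sign
$$
 \Delta_{\square'}f\equiv\pm\bigl(\Phi_\square(p)-\Phi_\square(p')\bigr)\bmod\lambda .
$$
\end{lemma}

\begin{proof}
Apply \eqref{diff} to all faces. The image of $A$ over $\Omega_{\square'}$ is a constant plus $x_0x_1\cdots x_{k-1}A'$, so $\square$ is flat, and $\Delta_{\square'}f\equiv bA'_sa$. The element of $\cH(\Omega_{\square'})$ with the same coordinates as $a$ is represented by a cocycle $\tilde a+x_0u$. Here $du=-\chi_0\cup\tilde a$, with $\chi_0=\chi_{p/p'}$. So $u\cup\tilde b-\chi_0\cup\epsilon$ is a $2$-cocycle, and its local invariants add up to zero.

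At $\Sigma$ and $Q$ the character $\chi_0$ is locally trivial. The invariants vanish at $\Sigma$ by the local conditions, and add up to $\pm bA_s'a$ over $Q$. At a place $v$ above a prime of $\square'$, the cocycle $u-\chi_0\cup\alpha_v$ is a coboundary, so the local class is $-\chi_0\cup\epsilon_v$. Its invariant is $\pm\ord_v(p/p')\,\epsilon_v(\Fr_v)$. At all other places everything is unramified.
\end{proof}

Call $(a,b)$ {\em $k$-admissible} if there are $\tau$-eigenvectors $\alpha,\beta\in S^\vee$, with signs $s_\alpha s_\beta=(-1)^k$, such that
\begin{equation}\label{adm}
 \beta(a)\alpha(b)-(-1)^k\alpha(a)\beta(b)\ne0 .
\end{equation}
The left side is $s_\beta\bigl(\beta(\tau a)\alpha(b)-\alpha(\tau a)\beta(b)\bigr)$. So if $\tau a$ and $b$ are independent, then $(a,b)$ is $k$-admissible for all even $k$ or for all odd $k$.

\begin{lemma}\label{equi}
Apart from cells with $o(X)$ members in total, every relevant cell has all $|P_i|\ge n$ and the following property. Let $k\le B$, let $(a,b)$ be $k$-admissible, and let $Z_i\subset P_i$ have $n$ elements, for $1\le i<k$. Let $c_\square\in\F_3$ be indexed by the flat $(k-1)$-cubes in $\prod Z_i$, and suppose that the functional $\sum c_\square\Delta_\square$ on functions on $\prod Z_i$ is non-zero. Then, uniformly,
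$$
 \sum_{p\in P_0}\psi\Bigl(\sum_\square c_\square\Phi_\square(p)\Bigr)=o(|P_0|).
$$
\end{lemma}

\begin{proof}
{\em A class function.} For each $\square$, the cochains $\tilde a,\tilde b,-\epsilon$ are the off-diagonal entries of a representation of $G_K$ with graded pieces $\mu_3$, $V\otimes\Omega^\vee$ and $\F_3$. If $g$ acts on $V$ as $-1$, its generalised $1$-eigenspace is a plane. On this plane $g$ is unipotent, with entry $-\phi_\square(g)$, where
$$
 \phi_\square(g)=\epsilon(g)-\langle(g-1)^{-1}\tilde a(g),\tilde b(g)\rangle .
$$
So $\phi_\square$ is a class function, and $\Phi_\square(p)=\phi_\square(g)+\phi_\square(\tau g\tau)$ for any Frobenius element $g$ above $p$.

Let $F'\subset F$ be the field fixed by $-1$. Define $\Theta$ on $G_{F'}$ by
$$
 \Theta(g)=\psi\Bigl(\sum c_\square\bigl(\phi_\square(g)+\phi_\square(\tau g\tau)\bigr)\Bigr)
$$
if $g$ acts on $V$ as $-1$, and by $\Theta(g)=0$ otherwise. It factors through an extension of $\Z/2$ by a $3$-group of bounded order, and such groups are supersolvable. It is unramified outside $3Nm'$ and the $Z_i$. Let $I$ be the subgroup generated by all inertia groups above the primes $\ell>y$ dividing $m'$. We will find a commutator $z\in I$ such that
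\begin{equation}\label{centre}
 \Theta(zg)=\omega\,\Theta(g)\quad\text{for all }g,\text{ with a constant }\omega\ne1 .
\end{equation}

{\em The commutator.} Let $L\subset L_0$ be generated over $K$ by the cube roots of the ratios within each $Z_i$. Let $S_L\subset H^1(L,V)$ be the Selmer group with the conditions of $S$ above $\Sigma$, unramified elsewhere. It contains the coordinates of all the $\tilde a$ and $\tilde b$, and its $\Gal(L/K)$-invariants are $S$. The classes in $S_L$ that vanish on $I$ form a module over this $3$-group, and its invariants lie in $\Sel^0(m)=0$. So there are no such classes, and since $V$ is absolutely irreducible, $I$ maps onto $\Hom(S_L,V)$.

The functionals $s\mapsto v^*(s(f_q^2))$ on $S_L$, with $q\in Q$ and $v^*$ a $\tau$-eigenvector in $V^\vee$, are eigenvectors for $\tau$. Their restrictions span $S^\vee$, so we may choose $\alpha,\beta$ in \eqref{adm} among them. By construction $\alpha(\tilde a)=\alpha(a)\cdot1$ and $\alpha(\tilde b)=\alpha(b)\vartheta$ for every $\square$, and likewise for $\beta$.

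Choose non-zero $v_\pm\in V^\pm$, and $g_1,g_2'\in I$ mapping to $\alpha\otimes v_+$ and $\beta\otimes v_-$. For $\sigma\in G_F$, put $g_2=\sigma g_2'\sigma^{-1}$, $z=[g_1,g_2]$ and $\pi_\square(\sigma)=\prod_{1\le i<k}\chi_i(\sigma)$. Then $\tilde a(z)=\tilde b(z)=0$, so $\phi_\square(zg)=\phi_\square(g)+\epsilon(z)$. Moreover $\vartheta(\sigma^{\pm1})=(\pm1)^{k-1}\pi_\square(\sigma)$, so
\begin{align*}
 -\epsilon(z)&=\langle\tilde a(g_1),\tilde b(g_2)\rangle-\langle\tilde a(g_2),\tilde b(g_1)\rangle\\
 &=e(v_+,v_-)\,\pi_\square(\sigma)\bigl(\beta(a)\alpha(b)-(-1)^k\alpha(a)\beta(b)\bigr).
\end{align*}
Conjugation by $\tau$ multiplies the images of $g_1$ and $g_2'$ by $s_\alpha$ and $-s_\beta$, and inverts $\sigma$ on $L$. Hence $\epsilon(\tau z\tau)=-s_\alpha s_\beta(-1)^{k-1}\epsilon(z)=\epsilon(z)$.

So \eqref{centre} holds as soon as $\sum c_\square\pi_\square(\sigma)\ne0$. By Kummer theory, for any functions $w_i:Z_i\to\F_3$ there is a $\sigma$ with $\pi_\square(\sigma)=\Delta_\square(\prod w_i)$ for all $\square$. These products span all functions on $\prod Z_i$, so a suitable $\sigma$ exists.

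{\em Cancellation.} The congruence conditions defining $P_0$ are detected by an average of cubic Dirichlet characters modulo $9Nm'$. Multiplying $\Theta$ by one of these preserves \eqref{centre}. By \eqref{centre}, $z$ acts non-trivially in every irreducible constituent of the product. So every constituent is ramified above some prime $\ell>y$ dividing $m'$.

Fix the $B+1$ intervals, and put $Y=X/\prod U_i$. For each $m'\le Y$ that occurs in a relevant cell, choose the cell, the other data and the constituent $\theta_{m'}$ whose sum over the primes of $F'$ with norm in the interval of $P_0$ is largest. Each $\theta_{m'}$ is ramified above $O(\log X)$ primes, so it occurs $O(Yy^{-1}\log X)$ times in this list. By Lemma \ref{sieve}, for any fixed $C_1$, all but $O(Y(\log X)^{-C_1})$ values of $m'$ have all the sums of the lemma $\ll U_0(\log X)^{-C_1-1}$.

There are at most $(\log X)^C$ choices of intervals, and at most $(\log X)^C$ relevant cells for each $m'$ and each such choice. Take $C_1$ large. Then the cells with exceptional $m'$, and the cells with some $|P_i|\le U_i(\log X)^{-C_1}$, have $o(X)$ members in total. All other relevant cells satisfy the lemma.
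\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
Take a relevant cell as in Lemma \ref{equi}, and $k\le B$. Say that a member $m$ is {\em ready at $k$} if $S_k(m)\times S_k'(m)$ contains a $k$-admissible pair. We claim that if $n$ is large in terms of $d$ and $B$, and $X$ is large, then for a uniformly random member
\begin{equation}\label{prob}
 \Pr\bigl(S_{k+1}(m)\ne S_k(m)\bigr)\ge\tfrac23\Pr(m\text{ is ready at }k)-1/B .
\end{equation}

Fix $p_k,\dots,p_B$ and $n$-element sets $Z_1,\dots,Z_{k-1}$, and let $Z_0$ be a list of $n$ independent random elements of $P_0$. It is enough to prove \eqref{prob} in expectation for the grid $Z=Z_0\times\dots\times Z_{k-1}$, which has $n^k$ points. We index $Z_0$ by $\{1,\dots,n\}$.

Partition $Z$ by the value of $A$ modulo $\lambda^k$. There are $O(1)$ parts, and $S_k$ and $S_k'$ are constant on each. By \eqref{diff}, the $k$-fold differences of $A$ vanish modulo $\lambda^k$. So $A$ modulo $\lambda^k$ is determined by its values on $k$ coordinate hyperplanes, and the parts belong to a family of $\exp(O(n^{k-1}))$ subsets that does not depend on $Z_0$. On a ready part $\mathcal E$, choose an admissible pair $(a,b)$ and lifts $\hat a,\hat b$. By \eqref{drop}, it suffices to show that, with probability tending to $1$ as $X\to\infty$ and then $n\to\infty$, the function $f\bmod\lambda$ has at most $|\mathcal E|/3+o(n^k)$ zeros on $\mathcal E$. As there are at most $9^d$ pairs, we may fix $(a,b)$.

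By Lemma \ref{equi} and Fourier inversion, the law of $(\Phi_\square(p))_\square$ for random $p\in P_0$ is within $o(1)$ of being invariant under adding $(\Delta_\square w)_\square$, for any function $w$ on $Z_1\times\dots\times Z_{k-1}$. So, up to an error $o(1)$ in probability, we may suppose that
$$
 \Phi_\square(p)=\Phi'_\square(p)+\Delta_\square w(p,\cdot)\qquad(p\in Z_0),
$$
where $w:Z\to\F_3$ is uniformly random and independent of $\Phi'$.

Given $\Phi'$ and $\mathcal E$, Lemma \ref{symbol} prescribes the differences of $u=f\mp w$ on all $k$-cubes contained in $\mathcal E$. The functions $u$ with these differences form an affine space. Its dimension is the size of a subset of $\mathcal E$ on which $u$ can be chosen freely, and such a subset contains no $k$-cube. By Erd\H os's theorem \cite{Erd}, a subset of $Z$ without $k$-cubes has $o(n^k)$ points. So there are only $\exp(o(n^k))$ possible pairs $(\mathcal E,u)$. For each of them and any $\eta>0$, Hoeffding's inequality shows that $u\pm w$ has more than $|\mathcal E|/3+\eta n^k$ zeros on $\mathcal E$ with probability at most $\exp(-2\eta^2n^k)$. A union bound now proves \eqref{prob}.

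If $r(m)\ge2$, we can choose $a\in S_{B+1}(m)$ and $b\in S_{B+1}'(m)$ with $\tau a$ and $b$ independent. Then $m$ is ready at $(B-1)/2$ or more levels $k\le B$. On the other hand, $S_k(m)$ drops at most $d$ times. Summing \eqref{prob} over $k$, we find that the proportion of members with $r(m)\ge2$ is at most $3(d+1)/(B-1)$.

Finally we pass from cells to integers. Put $\mathcal L=\frac1{48}\log(1/\delta)$, so that $\sum_{p\in I_i}1/p=\mathcal L+o(1)$. The cells have at most $(2+o(1))X\mathcal L^{B+1}$ members in total, counted with multiplicity. By the Tur\'an--Kubilius inequality, all but $O(X/\mathcal L)$ squarefree $m\le X$ belong to at least $\mathcal L^{B+1}/2$ cells, with an implied constant depending only on $B$. Choose $d$ for a given $\varepsilon$ as in Lemma \ref{moment}. Then all but $(\varepsilon+o(1))X$ squarefree $m\le X$ lie only in relevant cells. So the number of squarefree $m\le X$ with $r(m)\ge2$ is at most
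$$
 \Bigl(\varepsilon+\frac{12(d+1)}{B-1}+O_B(1/\mathcal L)+o(1)\Bigr)X .
$$
Let $X\to\infty$, then $\delta\to0$, then $B\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\begin{remark}
Heegner points over Kummer extensions were used by Darmon and Tian \cite{DT}, in towers with $m$ fixed. Congruences give non-vanishing in horizontal families in the work of Kriz and Li \cite{KL} and of Kriz and Nordentoft \cite{KN}, who also announce results for ring class characters. When such arguments avoid the anomalous primes, they lose a power of $\log X$. The role of these primes for pure cubic fields was already pointed out in \cite{Dok}.

On the Selmer side, Shnidman and Weiss \cite{SW} bound the average new rank in pure sextic fields for curves with a $3$-isogeny. Koymans and Smith \cite{KS} treat cubic twists of curves with $j=0$. Keliher and Park \cite{KP} treat cubic fields with a fixed resolvent disjoint from $\Q(E[3])$, in a non-standard ordering. Smith's theorems \cite{Smi} concern the family of all twists of given prime degree over a number field. Among the cubic characters of $K$, the $\chi_m$ form a thin subfamily.
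\end{remark}

\begin{remark}
Several ideas above are borrowed. Lemma \ref{rigid} is a form of the core vertex theory of Mazur and Rubin \cite{MR1} and Howard \cite{How}. The exchange of primes in the proof of Theorem \ref{converse} is Kolyvagin's \cite{Kol}. The comparison of orders of vanishing in Lemma \ref{primitive} is modelled on that of $\lambda$-invariants in \cite{GV,HM}. Lemma \ref{moment} follows the method of Heath-Brown \cite{HB}, with the amplification of Friedlander and Iwaniec \cite{FI} in Lemma \ref{sieve}. The use of cubes of twists, governing cochains and a random function on a grid is due to Smith \cite{Smi}.
\end{remark}

\begin{remark}
Theorem \ref{main} falls short of (b) in two ways: it needs (H1)--(H3), and it treats one class of $m$ modulo local cubes at $3N$. Some hypothesis on the sign is to be expected. If the sign is always $+1$, then Theorem \ref{selmer} and the parity conjecture imply that the rank grows only for a set of $m$ of density zero.

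We used (H3) only to know that the Kolyvagin system $\kappa(c_0,1)$ is non-zero modulo $3$. So it may be replaced by this weaker assumption, which is Kolyvagin's conjecture modulo $3$ for $E/K$; we have not been able to prove it in general. For semistable curves satisfying (H1) and (H2), the Birch--Swinnerton-Dyer formula leads one to expect (H3), for a suitable $\phi$, whenever the $3$-Selmer group of $E/K$ has order $3$. That formula has been announced in this range in \cite{OA}, but nothing here depends on it.
\end{remark}

\begin{example}
Let $E$ be the curve $y^2+y=x^3-x$ of conductor $37$, for which $E(\Q)=\Z\cdot(0,0)$. It satisfies (H1) by \cite[5.5.6]{Ser}, and (H2) because its discriminant is $37\equiv1\bmod3$. Its Heegner point of discriminant $-3$ is $y_K=\pm(0,0)$ by \cite{Zag}. This point is not divisible by $3$ over $K$, as $[K:\Q]=2$, so (H3) holds. The set $\cM$ consists of the squarefree $m>1$ with
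$$
 m\equiv\pm1\bmod9,\qquad m^{12}\equiv1\bmod37,
$$
and it makes up $37/456$ of all positive squarefree integers. For $100\%$ of these $m$, both the rank and the analytic rank of $E$ over $\Q(\sqrt[3]m)$ are exactly $2$.
\end{example}

\end{document}
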